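\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dett}{\operatorname{det}_2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Dproblem}[theorem]{$\dbar$ problem}
\numberwithin{equation}{section}

\begin{document}
\title[Long-time asymptotics of the two-dimensional Toda lattice]
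{Long-time asymptotics of the two-dimensional Toda lattice in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of every finite-energy solution of the two-dimensional Toda lattice on $\Z\times\R$, with no smallness, decay or spectral assumption. In the energy norm, the solution approaches a linear wave whose Fourier transform carries a slowly varying phase. This phase is an explicit linear functional of the initial data. The asymptotic profile is the same as $t\to+\infty$ and as $t\to-\infty$, and it contains the whole energy. A logarithmic weight on the data suffices for ordinary scattering, whereas ordinary scattering fails on a dense subset of the energy space. The proof is based on a $\dbar$ problem on a strip, for which we obtain estimates that survive approximation in the energy norm.
\end{abstract}

\maketitle
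\tableofcontents

\section{\bf Introduction}

The chain of equations
\begin{equation}\label{chain}
\partial_+\partial_-u_n=e^{u_{n+1}-u_n}-e^{u_n-u_{n-1}},\qquad n\in\Z,
\end{equation}
comes from the classical theory of surfaces. In the lectures of Darboux \cite{Darboux} it governs the invariants along a sequence of Laplace transformations of a hyperbolic equation. It is now called the {\it two-dimensional Toda lattice}, and its integrability was established by Mikhailov \cite{Mik}. With $\partial_\pm=\partial_t\pm\partial_x$, it is a nonlinear wave equation in one discrete and one continuous space variable.

Among its reductions are the ordinary Toda lattice and, for periods two and three in $n$, the sinh--Gordon and Tzitz\'eica equations. Such one-dimensional problems can be studied by the steepest descent method of Deift and Zhou \cite{DZ}; see Kr\"uger and Teschl \cite{KT} for the Toda lattice, and Huang, Wang and Zhu \cite{HWZ} for solitonless Schwartz solutions of the Tzitz\'eica equation. Much less is known about the full chain. Lipovskii and Shirokov \cite{LS1,LS2} gave a formal inverse scattering scheme and action-angle variables for rapidly decreasing data, and Villarroel and Ablowitz \cite{VA} developed the transform further. More recently, Mizumachi \cite{Miz} proved the linear stability of line solitons, and Calabrese, Biondini, Chong and Kevrekidis \cite{CBCK} studied dispersive shocks. Both kinds of waves have infinite energy. The elliptic variant of the lattice also has localized traveling lumps \cite{LW}.

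The closest relatives of \eqref{chain} are the defocusing Davey--Stewartson II equation and the KP-II equation, which is its long-wave limit. For the former, Perry \cite{Perry} obtained asymptotics in a weighted space, and Nachman, Regev and Tataru \cite{NRT} proved scattering for all data in $L^2$. For KP-II, Hadac, Herr and Koch \cite{HHK} proved scattering for small data in the critical space, and Grinevich \cite{Gr} showed that the direct transform of a large, exponentially decaying real potential is nonsingular. Chen \cite{Chen} recently proved that large localized KP-II solutions scatter, with the same state at $t=\pm\infty$. That paper also constructs $L^2$ solutions which do not scatter, using the phase produced by the $|X|^{-1}$ tail of the Green function. It does not describe the general $L^2$ solution.

Here we consider the initial value problem
\begin{equation}\label{IVP}
\begin{cases}
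u_{tt}-u_{xx}=(1-S^{-1})e^{r},\qquad r=(S-1)u,\\
(u,u_t)|_{t=0}=(u^0,u^1),
\end{cases}
\end{equation}
for a real function $u(n,x,t)$, where $S$ is the shift $n\mapsto n+1$, and we find the asymptotics of {\it all} solutions of finite energy. This settles the soliton resolution problem for \eqref{IVP} in the energy space: there are no solitons, and the radiation is a linear wave up to an explicit phase. We know of no scattering theorem for \eqref{IVP} in the literature.

We use the $\dbar$ method and the similarity principle \cite{Vekua}. As in \cite{Chen}, we identify a weak limit by testing against wave packets and then apply a nonlinear Plancherel identity. The difficulty is that, for finite-energy data, the Jost function cannot in general be normalized at spatial infinity, and the energy controls the scattering coefficient only with a weight that vanishes on the boundary of the spectral domain. Three facts overcome this. First, the renormalized logarithm of the Fredholm determinant is a convex function of the data (Lemma \ref{convex}), which gives compactness of the scattering data. Second, the ratio of neighboring Jost functions satisfies a sum-of-squares identity with exactly the energy weight (Proposition \ref{apriori}). Third, the long-range part of the logarithm of the Jost function is holomorphic in the spectral parameter, so that it can be estimated with the three-circles theorem (Lemma \ref{Nbound}).

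Section \ref{main} states the results. Section \ref{spectral} contains the spectral analysis and the proof of Theorem \ref{IST}, and Section \ref{longtime} proves Theorem \ref{asy}. The convexity lemma is proved in Appendix \ref{app}.

\section{\bf Main Results}\label{main}

Write $X=(n,x)\in\Lambda=\Z\times\R$ and $Y=(X,t)$. Integration over $\Lambda$ includes summation over $n$. The energy is
\[
E=\int_\Lambda\Big(\frac{u_t^2+u_x^2}{2}+e^r-1-r\Big)dX.
\]
The energy space $\cE$ consists of the real pairs $(u,u_t)$, with $u$ taken modulo constants, such that $u_x,r,u_t\in L^2(\Lambda)$. Since $r_x=(S-1)u_x$, the energy bounds $\|r\|_\infty$ and hence the norm of $\cE$. The nonlinearity $(1-S^{-1})(e^r-1-r)$ is Lipschitz from bounded subsets of $\cE$ to $L^2$. Thus \eqref{IVP} is globally well posed in $\cE$, and $E$ is conserved.

As usual in two dimensions, $C_c^\infty$ data are dense in $\cE$. We call their solutions {\it regular}. By finite propagation speed and Gronwall's inequality, a regular solution is smooth and {\it rapidly decreasing}: locally uniformly in $t$, it has bounded support in $x$ and decays with its derivatives faster than every exponential in $n$.

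Let $\hat U(k)=\int_\Lambda e^{-ik\cdot X}U\,dX$, where $k=(\eta,\xi)\in(\R/2\pi\Z)\times\R$. Put
\[
\omega=\big(\xi^2+4\sin^2(\eta/2)\big)^{1/2},\qquad U=\omega(D)u+iu_t.
\]
The map $(u,u_t)\mapsto U$ identifies $\cE$ with $L^2(\Lambda;\CC)$, and the linearized flow is $e^{-it\omega(D)}$. We parametrize the frequencies with $\eta\ne0$ by the strip $\Sigma=\{\zeta=\rho+i\theta:0<\theta<\pi\}$:
\[
k(\zeta)=(-2\theta,\,-2\sinh\rho\sin\theta),\qquad \omega=2\cosh\rho\sin\theta,\qquad dk=2\omega\,dA,
\]
where $dA=d\rho\,d\theta$. Set $z=e^\zeta$, $\partial=\partial_\zeta$, $\dbar=\partial_{\bar\zeta}$, and
\[
\Phi(Y;\zeta)=\Im(n\zeta+x\cosh\zeta+t\sinh\zeta),\qquad Z(X;\zeta)=n+x\sinh\zeta.
\]
Then $k\cdot X-\omega t=-2\Phi$, and $|Z|$ is comparable to $|X|$ locally uniformly in $\Sigma$. Finally, let
\[
\cH=L^2(\Sigma,4\omega\,dA),\qquad \cF U(\zeta)=-\frac{1}{4\pi}\hat U(k(\zeta)),
\]
so that $\|\cF U\|_\cH^2=\frac12\|U\|_2^2$.

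Our first result represents regular solutions of any size by the following problem.

\begin{Dproblem}\label{Dp}
Given $s\in L^1\cap L^\infty(\Sigma)$ and $Y$, find $\mu(Y;\cdot)$ such that:
\begin{itemize}
\item $\mu$ is bounded and continuous on $\overline\Sigma$, and real on $\partial\Sigma$;
\item $\dbar\mu=se^{-2i\Phi}\bar\mu$ in $\Sigma$;
\item $\mu\to1$ as $\rho\to+\infty$, uniformly in $\theta$.
\end{itemize}
\end{Dproblem}

\begin{theorem}\label{IST}
Let $u$ be regular. Its scattering coefficient $s$, given by \eqref{as} at $t=0$, is well defined and smooth on $\Sigma$, belongs to $L^1\cap L^\infty$, and satisfies
\begin{equation}\label{Planch}
\|s\|_\cH^2=E.
\end{equation}
The $\dbar$ problem \ref{Dp} has a unique solution, and $u(Y)=\lim_{\rho\to-\infty}\log\mu(Y;\zeta)$.
\end{theorem}
\begin{proof}
See Section \ref{proofIST}.
\end{proof}

For data in $\cE$, let $r^0=(S-1)u^0$ and define the phase correction
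\begin{equation}\label{Theta}
\Theta(t,\zeta)=\frac1{2\pi}\Re\int_{1<|X|<|t|}\frac{u^1(X)+r^0(X)\cosh\zeta}{n+x\sinh\zeta}\,dX .
\end{equation}
It is harmonic in $\zeta$. By the Cauchy--Schwarz inequality, $\Theta(t)=o(\sqrt{\log|t|})$ and $\Theta(2t)-\Theta(t)\to0$, locally uniformly in $\Sigma$. The main result is as follows.

\begin{theorem}\label{asy}
For every $(u^0,u^1)\in\cE$ there is a unique $f\in\cH$ such that the solution of \eqref{IVP} satisfies
\begin{equation}\label{mainasy}
\lim_{t\to\pm\infty}\big\|\cF U(t)-e^{-i\omega t-i\Theta(t)}f\big\|_\cH=0 .
\end{equation}
The profile $f$ depends continuously on the data, and $\|f\|_\cH^2=E$. Moreover, $\|r(t)\|_\infty\to0$ as $t\to\pm\infty$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item If $\int_{|X|>1}(|u^1|+|r^0|)|X|^{-1}dX<\infty$, then $e^{it\omega(D)}U(t)$ converges in $L^2$, to the same limit as $t\to\pm\infty$. This holds if $u^1$ and $r^0$ remain in $L^2$ after multiplication by $\log^\gamma(2+|X|)$ for some $\gamma>1/2$.
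\item For a dense set of data in $\cE$, $e^{it\omega(D)}U(t)$ tends to zero weakly and has no strong limit.
\end{enumerate}
\end{corollary}
\begin{proof}[Proof of Theorem \ref{asy} and Corollary \ref{cor}]
See Section \ref{proofasy}.
\end{proof}

\begin{remark}
In particular, \eqref{IVP} has no nontrivial traveling waves or breathers of finite energy. We do not address whether the map $(u^0,u^1)\mapsto f$ is injective or surjective.
\end{remark}

\section{\bf Spectral analysis}\label{spectral}

All solutions in this section are regular. We write $\cC\gamma=\frac1{\pi\zeta}*\gamma$ for the planar Cauchy transform.

Call a family of functions on a planar domain {\it tame} if it is bounded in $W^{1,\nu}_\loc$ for every $\nu<2$. Tame families are closed under products and are precompact in $L^\nu_\loc$ for every $\nu<\infty$. By Trudinger's inequality, the exponentials of a bounded family in $H^1_\loc$ are tame. Consequently,
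\begin{equation}\label{tame}
\text{if $|\dbar m|\le b|m|$ with $b,m$ bounded in $L^2_\loc$, then $m$ is tame.}
\end{equation}
Indeed, on a disc $D$ the function $m\exp(-\cC(\one_D\dbar m/m))$ is holomorphic and bounded in $L^1$.

\subsection{Lax pair}
Put $p=u_t+u_x$. Equation \eqref{chain} is the compatibility condition of
\begin{equation}\label{Lax}
\partial_+\Psi=(S+p)\Psi,\qquad \partial_-\Psi=-S^{-1}(e^r\Psi).
\end{equation}
The $x$-part is $L_0\Psi=V\Psi$, with the operators
\[
L_0=2\partial_x-S-S^{-1},\qquad V=p+S^{-1}(e^r-1).
\]
The free solution is $\psi_0=e^{n\zeta+x\cosh\zeta}$.

\subsection{Direct scattering problem}
Fix $t$, and let the solution be supported in $|x|<L$. For $\zeta\in\overline\Sigma$ define
\[
G(X;\zeta)=\frac1{4\pi}\int_{-\pi}^{\pi}\psi_0(X;\rho+i\tau)\big(\one_{x>0}-\one_{|\tau|<\theta}\big)d\tau,\qquad \Gamma=G/\psi_0 .
\]
We use the same letters for the convolution operators. The function $G$ is real and $L_0G=\delta$, so $GL_0\gamma=\gamma$ for rapidly decreasing $\gamma$. The first term of $G$ is independent of $\zeta$ by Cauchy's theorem, and the second equals $-(4\pi i)^{-1}\int_{\bar\zeta}^\zeta\psi_0$. Hence
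\begin{equation}\label{dG}
\partial G=-\frac{\psi_0}{4\pi i},\qquad \dbar G=\frac{\bar\psi_0}{4\pi i}.
\end{equation}
The integrand of $\Gamma$ is bounded by $\exp(-|x|\cosh\rho\,|\cos\tau-\cos\theta|)$, so
\begin{equation}\label{Gbound}
|\Gamma|\le C\min\big\{(1+|x|\cosh\rho)^{-1/2},\ (1+|x|\omega)^{-1}\big\}.
\end{equation}
Locally uniformly in $\Sigma$, we also have
\begin{equation}\label{Gtail}
\Gamma=\frac i{4\pi}\Big(\frac1Z-\frac{e^{-2i\Phi(X,0)}}{\bar Z}\Big)+O(|X|^{-2}),\qquad |X|\ge1 .
\end{equation}
This follows from two integrations by parts near $\tau=\pm\theta$. Elsewhere the integrand is exponentially small if $|x|\ge c|X|$, and its exponent is nonstationary if $|x|\le c|X|$, with $c$ small.

The Jost function $\psi=\psi_0\mu$ is defined by
\begin{equation}\label{Jost}
\psi=\psi_0+GV\psi,\qquad\text{that is,}\qquad \mu=1+\Gamma V_\zeta\mu,
\end{equation}
where $V_\zeta=p+z^{-1}S^{-1}(e^r-1)$. The operator $\Gamma V_\zeta$ is Hilbert--Schmidt on $L^2(\Z\times[-L,L],\langle n\rangle^{-2}dX)$. So is $GV$, locally in $\zeta$, with a suitable exponential weight. They have the same regularized determinant $\dett$; see \cite[Chapter 9]{Simon} for its standard properties. This determinant is real and smooth on $\overline\Sigma$. It equals $1$ on $\partial\Sigma$, where $GV$ is a Volterra operator.

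\begin{lemma}\label{convex}
The determinant $\dett(1-GV)$ is positive. For each $\zeta$,
\[
F(\zeta)=\log\dett(1-GV)+\frac{e^{-\rho}\sin\theta}{2\pi}\int_\Lambda(e^r-1)\,dX
\]
is a nonnegative convex function of the rapidly decreasing pair $(u,u_t)$.
\end{lemma}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

Thus \eqref{Jost} is uniquely solvable on $\overline\Sigma$, and $\mu$ is real on $\partial\Sigma$. Set
\begin{equation}\label{as}
a=\int_\Lambda\psi_0^{-1}V\psi\,dX,\qquad s=\frac1{4\pi i}\int_\Lambda\bar\psi_0^{-1}V\psi\,dX .
\end{equation}
By \eqref{dG}, the operators $\partial G$ and $\dbar G$ have rank one. Differentiating \eqref{Jost} and the determinant gives
\begin{equation}\label{dbarpsi}
\dbar\psi=s\bar\psi,\qquad 4\pi i\,\partial F=a-\int_\Lambda u_t\,dX,\qquad \dbar a=-4\pi i|s|^2 .
\end{equation}
In particular,
\begin{equation}\label{LapF}
-\Delta F=4|s|^2\ \text{ in }\Sigma,\qquad F=0\ \text{ on }\partial\Sigma .
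\end{equation}

\subsubsection{The behavior as $\rho\to+\infty$}
By \eqref{Gbound}, $\Gamma V_\zeta$ has norm $O(e^{-\rho/2})$ on $L^\infty$, uniformly in $\theta$. Hence $\mu=1+O(e^{-\rho/2})$ and
\[
|s|\le Ce^{-\rho/2}+C(1+|\sinh\rho|\sin\theta)^{-1}.
\]

\subsubsection{The behavior as $\rho\to-\infty$}
The pole of $V_\zeta$ at $z=0$ is removed by a gauge transformation, as is done for the Tzitz\'eica equation in \cite{HWZ}. The function $u^\sharp(n,x,t)=-u(-n,x,-t)$ is a solution with the same energy, and
\begin{equation}\label{refl}
\psi^\sharp(n,x,t;-\bar\zeta)=\overline{(e^{-u}\psi)(-n,x,-t;\zeta)} .
\end{equation}
Indeed, substitution shows that the right-hand side solves the $x$-part for $u^\sharp$. It solves the integral equation because $(e^{-u}-1)\psi$ is rapidly decreasing and $G(-n,x;\zeta)=G(n,x;-\bar\zeta)$.

Since $V\psi=L_0\psi$, the integrals \eqref{as} do not change when a rapidly decreasing function is added to $\psi$ under $L_0$. At $t=0$ we therefore have $a^\sharp(-\bar\zeta)=\overline{a(\zeta)}$ and $|s^\sharp(-\bar\zeta)|=|s(\zeta)|$. By \eqref{dbarpsi} and the boundary condition, $F^\sharp(-\bar\zeta)=F(\zeta)$. It follows that $\mu\to e^u$ as $\rho\to-\infty$ and that $s\in L^1\cap L^\infty(\Sigma)$.

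\subsection{The Plancherel identity}

\begin{proposition}\label{Pl}
Identity \eqref{Planch} holds, and $F$ is the Green potential of $4|s|^2$ in $\Sigma$.
\end{proposition}
\begin{proof}
For large $\rho$, \eqref{Gbound} gives $\|\Gamma V_\zeta\|_{HS}^2\le C\min\{\rho e^{-\rho},1/\omega\}$. Thus $F\to0$ uniformly and $F\le C/\omega$. The same holds as $\rho\to-\infty$, so the second assertion follows from \eqref{LapF}.

For fixed $\theta$, let $R(X)=\int_\Lambda p(X+X')p(X')\,dX'$. Then
\[
\log\dett(1-GV)=-\frac12\int_\Lambda G(X)G(-X)R(X)\,dX+o(e^{-\rho}),\qquad\rho\to+\infty.
\]
The integrand is even. Substitute $x=2e^{-\rho}y$. For $y>0$,
\[
-G(X)G(-X)\to\frac1{16\pi^2}\iint_{|\tau'|<\theta<|\tau|<\pi}e^{in(\tau-\tau')+y(e^{i\tau}-e^{i\tau'})}d\tau\,d\tau',
\]
with the majorant $C(1+y\sin\theta)^{-2}$. Therefore $e^\rho\log\dett(1-GV)$ tends to
\[
\frac1{8\pi^2}\sum_nR(n,0)\iint_{|\tau'|<\theta<|\tau|<\pi}\cos n(\tau-\tau')\,\Re\frac1{e^{i\tau'}-e^{i\tau}}\,d\tau\,d\tau' .
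\]
Put $\tau=\alpha+\beta/2$ and $\tau'=\alpha-\beta/2$ modulo $2\pi$, with $0<\beta<2\pi$. The real part equals $\sin\alpha/(2\sin(\beta/2))$. The set of $\alpha$ where both $|\tau|,|\tau'|<\theta$ is symmetric, so we may integrate over the whole arc $|\alpha-\beta/2|<\theta$. This gives $\sin\theta$ for every $\beta$, and only $n=0$ survives. Since $\int_\Lambda r=0$, we obtain
\[
e^\rho F\to\frac{\sin\theta}{2\pi}E_+,\qquad E_\pm=\int_\Lambda\Big(\frac{(u_t\pm u_x)^2}2+e^r-1-r\Big)dX .
\]
On the other hand, \eqref{LapF} implies
\[
\int_0^\pi F(\rho+i\theta)\sin\theta\,d\theta=2\int_\Sigma e^{-|\rho-\rho'|}|s(\zeta')|^2\sin\theta'\,dA' .
\]
Multiplying by $e^\rho$ and letting $\rho\to\infty$ gives $E_+=8\int|s|^2e^\rho\sin\theta\,dA$. By reflection, $E_-=8\int|s|^2e^{-\rho}\sin\theta\,dA$. The mean of these identities is \eqref{Planch}.
\end{proof}

\subsection{Proof of Theorem \ref{IST}}\label{proofIST}
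Let $\Psi=e^{t\sinh\zeta}\psi$ and $\Xi=(2\partial_t-S-p+S^{-1}e^r)\Psi$. Compatibility gives $L_0\Xi=V\Xi$. By \eqref{Jost}, $\Xi=G\gamma$ with $\gamma$ rapidly decreasing. Hence $\Xi=GV\Xi$, so $\Xi=0$ and $\Psi$ solves \eqref{Lax}. So do $\bar\Psi$ and $\dbar\Psi$, which are proportional at each time by \eqref{dbarpsi}. Thus $\dbar\Psi=s\bar\Psi$ for all $t$, where from now on $s$ is computed at $t=0$. This shows that $\mu$ solves the $\dbar$ problem \ref{Dp}.

For $\gamma\in L^1\cap L^\infty(\Sigma)$ put
\[
\cC_\Sigma\gamma(\zeta)=\frac1\pi\int_\Sigma\Big(\frac{\gamma(\zeta')}{e^{\zeta-\zeta'}-1}+\frac{\overline{\gamma(\zeta')}}{e^{\zeta-\bar\zeta'}-1}\Big)dA' .
\]
This function is bounded, continuous and real on $\partial\Sigma$, and $\dbar\cC_\Sigma\gamma=\gamma$. It tends to zero as $\rho\to+\infty$ and to a real number as $\rho\to-\infty$. Suppose that $m$ is continuous on $\overline\Sigma$, real on $\partial\Sigma$, and $|\dbar m|\le|s||m|$. By the Schwarz reflection principle,
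\begin{equation}\label{sim}
m\exp\big(-\cC_\Sigma(\dbar m/m)\big)\ \text{ extends holomorphically to } z\in\CC\setminus\{0\}.
\end{equation}
Applying this and Liouville's theorem to a difference of two solutions proves uniqueness. Applying it to $\mu$ gives
\begin{equation}\label{ell}
\mu=e^\ell,\qquad \ell=\cC_\Sigma g,\qquad g=s\bar\Psi/\Psi=se^{-2i\Phi-2i\Im\ell}.
\end{equation}
Since $\mu\to e^u$ as $\rho\to-\infty$, the theorem follows. \qed

\subsection{A priori estimates for the eigenfunctions}
For fixed $Y$, write $z=z_1+iz_2$ and define
\[
v=(S-1)\ell,\quad w=\frac{S\Psi}{\Psi}=ze^v,\quad h=\frac{\Im w}{z_2},\quad A=\frac{\partial_zw}h-1,\quad B=\frac{\partial_{\bar z}w}h .
\]
For real $c$, apply \eqref{sim} to $m=zS\mu-c\mu$. The holomorphic function is then $z$ plus a real constant, so $w\ne c$ in $\Sigma$. Thus $h>0$ and $|\Im v|<\pi$. Also $\dbar w=-2ig\Im w$. With $d\nu=dz_1dz_2/z_2$, this gives
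\begin{equation}\label{B}
|B|^2d\nu=4|s|^2e^\rho\sin\theta\,dA .
\end{equation}
Let $Q_\rho=[\rho,\rho+1]\times[\pi/4,3\pi/4]\subset\Sigma$.

\begin{proposition}\label{apriori}
For every $Y$,
\begin{equation}\label{AB}
\int|A|^2d\nu\le\int|B|^2d\nu\le E,\qquad \int_0^\pi|\log h|^2\sin\theta\,d\theta\le4Ee^{-\rho}.
\end{equation}
With constants depending only on an upper bound for $E$, the functions $v$ and $\log h$ are bounded in $H^1_\loc(\Sigma)$, and for $\rho\ge0$,
\begin{equation}\label{Qrho}
\|w-z\|_{L^1(Q_\rho)}\le Ce^{\rho/2},\qquad \|1/w\|_{L^1(Q_\rho)}\le Ce^{-\rho}.
\end{equation}
\end{proposition}
\begin{proof}
Write $w=w_1+iw_2$ and $\partial_i=\partial/\partial z_i$. For any smooth $w$ with $w_2>0$,
\begin{gather}
z_2\partial_1\log h=\Im(A+B),\qquad z_2\partial_2\log h=\Re(A-B),\label{gradh}\\
\frac{|B|^2-|A|^2}{z_2}=\partial_2\big(\log h+\Re(A+B)\big)+\partial_1\Im(A-B).\label{null}
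\end{gather}
Indeed, $\Re(A+B)=h^{-1}\partial_1w_1-1$ and $\Im(A-B)=-h^{-1}\partial_2w_1$, and both sides of \eqref{null} equal
\[
-\frac{z_2\det Dw}{w_2^2}+\frac{\partial_1w_1+\partial_2w_2}{w_2}-\frac1{z_2}.
\]

First replace $s$ by $\chi s$, where $\chi\in C_c^\infty(\Sigma)$ and $0\le\chi\le1$. The equation $\mu=1+\cC_\Sigma(\chi se^{-2i\Phi}\bar\mu)$ is solvable by uniqueness and the Fredholm alternative. The corresponding $w$ has $w_2>0$ as above. It is holomorphic near the real axis and real on it, and $w=z+c+O(1/z)$ at infinity. On the real axis $A=B=0$ and $h=w'>0$, and $\int_\R(w'-1)\,dz_1=0$. Integrating \eqref{null} gives
\[
\int(|B|^2-|A|^2)\,d\nu=\int_\R(w'-1-\log w')\,dz_1\ge0 .
\]
By \eqref{B} and \eqref{gradh},
\begin{equation}\label{Dir}
\int_\Sigma|\nabla_\zeta\log h|^2e^\rho\sin\theta\,dA\le4E.
\end{equation}
Integrating from $\rho=+\infty$ and using the Cauchy--Schwarz inequality gives the last bound in \eqref{AB}. Now let $\chi\uparrow1$. By \eqref{ell}, the Arzel\`a--Ascoli theorem and uniqueness, the solutions converge locally uniformly. So \eqref{AB} and \eqref{Dir} hold for $s$, by weak lower semicontinuity.

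By \eqref{refl}, at the corresponding point we have $w^\sharp(-\bar\zeta)=\overline{e^r/w(\zeta)}$. Hence
\[
2\Re v(\zeta)=r+\log h(\zeta)-\log h^\sharp(-\bar\zeta).
\]
Thus $v$ is bounded in $L^2_\loc$. Since $|\dbar v|\le2|s|$, it is bounded in $H^1_\loc$.

On $Q_\rho$, the $H^1$ norm of $\log h$ and the $L^2$ norms of $A,B$ are $O(e^{-\rho/2})$. By Trudinger's inequality, $h^{\pm1}$ is bounded in $L^2(Q_\rho)$. This gives the bound on $1/w$, because $|w|\ge hz_2$. It also gives $\|\nabla_\zeta(w-z)\|_{L^1(Q_\rho)}\le Ce^{\rho/2}$. Poincar\'e's inequality along a chain of rectangles from $Q_0$ to $Q_\rho$ completes the proof.
\end{proof}

\subsection{Compactness of the scattering data}
Normalize the scattering coefficient at the origin by setting
\[
\tilde s=g(0)=s\,\overline{\psi(0)}/\psi(0).
\]

\begin{proposition}\label{compact}
Let $u_{(j)}$ be regular solutions whose data converge in $\cE$. Then $\{\tilde s_j\}$ is precompact in $\cH$.
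\end{proposition}
\begin{proof}
{\it Step 1: tightness.} Let $\phi$ be one of the functions
\[
\phi^\epsilon=\min\{\omega,\epsilon\},\qquad \phi_R=\min\{\omega,Re^{-|\rho|}\sin\theta\}.
\]
As a minimum of harmonic functions, $\phi$ is superharmonic. It is bounded and vanishes on $\partial\Sigma$, so it is the Green potential of the positive measure $-\Delta\phi$. By Proposition \ref{Pl} and Lemma \ref{convex},
\[
I_\phi=4\int|s|^2\phi\,dA=\int F\,d(-\Delta\phi)
\]
is a convex function of the data, and $0\le I_\phi\le E$. It is therefore Lipschitz for the norm of $\cE$ on bounded sets, with a constant independent of $\phi$. Hence the limits $I_{\phi^\epsilon}\to0$ as $\epsilon\to0$ and $E-I_{\phi_R}\to0$ as $R\to\infty$ are uniform in $j$. Since $\phi_R\le\omega/2$ for $|\rho|>\log R$, the measures $|s_j|^2\omega\,dA$ are tight in $\Sigma$.

It remains to prove precompactness in $L^2(K)$ for compact $K\subset\Sigma$. We work on a fixed compact neighborhood of $K$.

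{\it Step 2: resolvent bounds.} Fix a large $J$. For $j\ge J$, write the $j$-th data as $\mathbf u'+\mathbf u_J$, where $\mathbf u_J$ are the $J$-th data and $\mathbf u'$ is small in $\cE$. Constants may depend on $J$ but not on $j$. Let $V'+W_\tau$ be the potential of $\mathbf u'+\tau\mathbf u_J$, so that
\[
W_\tau=\tau p_J+S^{-1}e^{r'}(e^{\tau r_J}-1),\qquad W=W_1.
\]
Its coefficients are bounded. Choose a compact $\Lambda_0\ni0$ containing their supports and the unit shifts of these supports.

By \eqref{Gbound}, \eqref{Gtail} and the weak Young inequality, $\Gamma$ maps $L^{4/3}$ to $L^4$. The operator $V'_\zeta:L^4\to L^{4/3}$ is small, and $\Gamma\in L^4$. The Neumann series for $G'=(1-GV')^{-1}G$ thus shows that $GV'G'$ and $G'=G+GV'G'$ have bounded kernels on $\Lambda_0\times\Lambda_0$.

Since $1-G(V'+W_\tau)=(1-GV')(1-G'W_\tau)$, the product rule for $\dett$ gives
\begin{align*}
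\log\dett(1-G'W_\tau)={}&F[\mathbf u'+\tau\mathbf u_J]-F[\mathbf u']+\tr(GV'G'W_\tau)\\
&-\frac{e^{-\rho}\sin\theta}{2\pi}\int_\Lambda e^{r'}(e^{\tau r_J}-1)\,dX .
\end{align*}
The left-hand side vanishes to second order at $\tau=0$. By Lemma \ref{convex}, the second derivative of the right-hand side is at least $-C$ on $[0,1]$. So $\dett(1-G'W)\ge e^{-C}$. Carleman's inequality
\[
\|(1-T)^{-1}\|\le|\dett(1-T)|^{-1}\exp\big(C(1+\|T\|_{HS}^2)\big)
\]
now bounds $(1-G'W)^{-1}$ on $L^2(\Lambda_0)$.

{\it Step 3: compactness.} Let $\psi'$ be the Jost function of $V'$, and let $\psi^*$ be the row vector $\psi_0^{-1}(1-V'G)^{-1}$. By \eqref{dG},
\[
\dbar\psi^*=-\overline{s'}\,\overline{\psi^*},\qquad -4\pi i\,\partial G'(X,X')=\psi'(X)\psi^*(X').
\]
For $X,X'\in\Lambda_0$, the real bounded function $G'(X,X';\cdot)$ therefore satisfies $|\Delta G'|\le C|s'||\nabla G'|$. Multiplying by $\chi^2G'$, with $\chi$ a cutoff, and integrating by parts bounds $\nabla G'$ in $L^2_\loc$. Since $\psi=\psi'+G'W\psi$, Step 2 shows that $\psi(X)\psi^*(X')$ is bounded in $L^2_\loc$. It is tame by \eqref{tame}.

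By \eqref{Lax} and Proposition \ref{apriori}, $\ell(X,0)-\ell(0)$ is bounded in $L^2_\loc$ for $X\in\Lambda_0$. Its $\dbar$ derivative is at most $2|s|$, so it is bounded in $H^1_\loc$, and $\psi(X)/\psi(0)$ is tame too. Finally, the resolvent identity gives
\[
\tilde s-s'\,\frac{\overline{\psi(0)}}{\psi(0)}=\frac1{4\pi i}\int_{\Lambda_0}\overline{\psi(0)\psi^*}\;W\Big(\frac{\psi}{\psi(0)}\Big)dX .
\]
The right-hand side is tame, hence precompact in $L^2(K)$. By \eqref{Planch}, $\|s'\|_\cH$ is arbitrarily small for large $J$. So $\{\tilde s_j\}$ is totally bounded in $L^2(K)$.
\end{proof}

\section{\bf Long-time asymptotics for the two-dimensional Toda lattice}\label{longtime}

Until Section \ref{proofasy}, $u_{(j)}$ is a sequence of regular solutions whose data converge in $\cE$. We usually omit the index $j$. Unless otherwise stated, bounds are uniform in $j$ and $t$. The notation $\|\cdot\|_\nu$ refers to $L^\nu(\Lambda)$.

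\subsection{Decay away from the origin}

\begin{proposition}\label{decay}
As $|Y|\to\infty$, uniformly in $j$, we have $r(Y)\to0$, $v(Y)\to0$ in $L^2_\loc(\Sigma)$, and $g(Y)\rightharpoonup0$ weakly in $L^2_\loc(\Sigma)$.
\end{proposition}
\begin{proof}
Take any sequence of pairs $(j,Y)$ with $|Y|\to\infty$; we pass to subsequences freely. We have $g(Y)=\tilde se^{-2i\varphi}$, where $\varphi=\Phi(Y)+\Im(\ell(Y)-\ell(0))$. Let $x_\pm=(t\pm x)/2$. Integrating \eqref{Lax} along three coordinate segments gives
\[
\varphi=n\,[\arg w]+x_+[\Im w]-x_-[\Im(e^r/w)],
\]
where the brackets denote averages over the segments. So $\varphi/|Y|$ is bounded in $L^1_\loc$. Locally $\varphi$ is a harmonic function plus a function bounded in $H^1$, since $|\dbar\ell|=|s|$. Hence $\varphi/|Y|$ converges to a harmonic function $\varphi_\infty$.

Let $(n,x_+,x_-)/|Y|\to(c_0,c_+,c_-)\ne0$. By \eqref{Qrho},
\[
\|\varphi_\infty-c_0\theta-c_+\Im z\|_{L^1(Q_\rho)}\le C\big(|c_+|e^{\rho/2}+e^{-\rho/2}\big),\qquad\rho\ge0 .
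\]
If $\varphi_\infty$ were constant, this would force $c_+=0$ and then $c_0=0$, and reflection would give $c_-=0$. Thus $\varphi_\infty$ has only isolated critical points. Away from them, apply nonstationary phase to the harmonic part of $\varphi$ and compactness to the remainder. This gives $e^{-2i\varphi}\rightharpoonup0$ weak-$*$ in $L^\infty$. Proposition \ref{compact} then gives $g(Y)\rightharpoonup0$.

By Proposition \ref{apriori}, we may assume that $r(Y)\to r_\infty$ and that $v$ and $\log h$ converge weakly in $H^1_\loc$. Since $\dbar w=-2ig\Im w\rightharpoonup0$, the limit $w_\infty$ is holomorphic. Thus $A\rightharpoonup A_\infty$ and $B\rightharpoonup0$ in $L^2_\loc$, where $A_\infty$ is associated with $w_\infty$. The right-hand side of \eqref{null} is weakly continuous. For a cutoff $0\le\chi\le1$, \eqref{AB} therefore gives
\[
\int\chi|A_\infty|^2d\nu=\lim\int\chi(|A|^2-|B|^2)\,d\nu\le\limsup\int(1-\chi)|B|^2d\nu .
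\]
By \eqref{B} and Proposition \ref{compact}, the last expression tends to zero as $\chi\uparrow1$. So $A_\infty=0$, and the holomorphic function $\partial_zw_\infty=h_\infty$ is real, hence constant. By \eqref{AB} it equals $1$, and $w_\infty=z+c$. Reflection gives $e^{r_\infty}/w_\infty=z^{-1}+c'$. Multiplying these relations shows that $c=c'=r_\infty=0$.
\end{proof}

\subsection{Separation of the holomorphic part}
Let $D'\Subset D\Subset\Sigma$ be discs or rectangles, and let $\chi\in C_c^\infty(\Sigma)$ equal $1$ on $D$. Suppressing $t$, write
\[
\ell(X)=H(X)+\lambda(X),\qquad\lambda(X)=\cC(\chi g(X)).
\]
Then $H$ is holomorphic in $D$, and $\lambda$ is bounded in $H^1_\loc$. By Proposition \ref{decay}, $\lambda\to0$ in $L^2_\loc$ as $|Y|\to\infty$. For $b\in L^2$ supported in $D'$, put
\[
b_X=b\,e^{-2i\Phi(X,t)-2i\Im H(X)}.
\]

\begin{lemma}\label{FIO}
We have
\begin{equation}\label{H2}
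\int_\Lambda\|b_X\|_{H^{-2}}^2dX\le C\|b\|_{L^2}^2 .
\end{equation}
If $0<\sigma<1$, $\cO\subset\Lambda$ has finite measure, and $\chi'\in C_c^\infty(D')$, then
\begin{equation}\label{Hs}
\int_\cO\|\chi'g(X)\|_{H^{-\sigma}}^2dX\le C|\cO|^{1-\sigma}\|\chi's\|_{L^2}^2,
\end{equation}
where $C$ is independent of $\cO$ and $\chi'$.
\end{lemma}
\begin{proof}
The $x$-part of \eqref{Lax} reads
\begin{equation}\label{Ric}
2\ell_x=z(e^v-1)+p+z^{-1}S^{-1}(e^{r-v}-1).
\end{equation}
Since $p$ is real, Propositions \ref{apriori} and \ref{decay} give, for every $\epsilon>0$,
\[
\|\Im H(X)-\Im H(X')\|_{L^1(D)}\le\epsilon|X-X'|+C_\epsilon .
\]
By harmonicity, the same type of bound holds for all derivatives on compact subsets of $D$. On the other hand, $|\nabla_\zeta\Phi(X-X',0)|=|Z(X-X')|\ge c|X-X'|$.

Let $Tb(X)=\int\chi_1b_X\,dA$, where $\chi_1\in C_c^\infty(D)$ equals $1$ on $D'$. Nonstationary phase shows that the kernel of $TT^*$ is $O(\langle X-X'\rangle^{-3})$, so $T$ is bounded from $L^2$ to $L^2(\Lambda)$. Apply this to modulations of $b$. The Fourier transform of $b_X$ in $\zeta$ then satisfies
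\[
\sup_{y\in\R^2}\int_\Lambda|\widehat{b_X}(y)|^2dX+\sup_X\int_{\R^2}|\widehat{b_X}(y)|^2dy\le C\|b\|_{L^2}^2 .
\]
This implies \eqref{H2}. Splitting at $|y|=|\cO|^{1/2}$ gives $\int_\cO\|b_X\|^2_{H^{-\sigma}}dX\le C|\cO|^{1-\sigma}\|b\|^2_{L^2}$. Finally, $\chi'g=(\chi's)_Xe^{-2i\Im\lambda}$, and functions in $H^1\cap L^\infty(\R^2)$ are multipliers on $H^{\pm\sigma}(\R^2)$.
\end{proof}

Since $D'$ is arbitrary, \eqref{Hs} also holds for $\chi$. With $\sigma=3/4$, it shows that the bounded function $X\mapsto\|\lambda(X)\|_{L^2(D)}$ is bounded in weak $L^{8/3}$. Hence
\begin{equation}\label{lam}
\big\|\,\|\lambda(X)\|_{L^2(D)}\big\|_3\le C .
\end{equation}

\subsection{The Riccati equation}
Let $P_\zeta=\psi_0^{-1}L_0\psi_0=2\partial_x-z(S-1)+z^{-1}(1-S^{-1})$. Equation \eqref{Ric} becomes $P_\zeta(\ell-u/2)=q+N$, where
\[
q=u_t+\tfrac12(z+z^{-1}S^{-1})r,\qquad N=z(e^v-1-v)+z^{-1}S^{-1}(e^{r-v}-1-r+v).
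\]
The symbol of $P_\zeta$ is $2i\xi$ on $\eta=0$, and
\begin{equation}\label{symbol}
P_\zeta(k(\zeta'))=4i\sin\theta'\,\big(\sinh(\zeta-i\theta')-\sinh\rho'\big).
\end{equation}
It vanishes only at $k=0$ and $k=k(\zeta)$. Near $\zeta=\zeta'$, the expression \eqref{symbol} equals $2i\omega(\zeta')(\zeta-\zeta')+O(|\zeta-\zeta'|^2)$.

For fixed $j,t$ we have $\mu-1=O(|X|^{-1})$ by \eqref{Gtail}. By \eqref{ell} and Proposition \ref{decay}, $\ell\to0$ as $|X|\to\infty$. So $\ell=O(|X|^{-1})$ and $N=O(|X|^{-2})$, locally uniformly in $\zeta$, with constants that may depend on $j,t$. A function in $L^4$ whose Fourier transform has finite support vanishes. Therefore
\begin{equation}\label{ellG}
\ell-u/2=\Gamma(q+N).
\end{equation}

\begin{lemma}\label{Nbound}
For compact $K\subset\Sigma$, the function $X\mapsto\|N(X)\|_{L^1(K)}$ is bounded in $L^{5/3}(\Lambda)$.
\end{lemma}
\begin{proof}
We have $|e^v-1-v|\le C|v|^{9/5}e^{2|v|}$. By H\"older's and Trudinger's inequalities,
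\begin{equation}\label{N95}
\|N\|_{L^1(K)}\le C\big(\|v\|_{L^2(K)}+\|S^{-1}v\|_{L^2(K)}+|S^{-1}r|\big)^{9/5}.
\end{equation}
It suffices to bound $\|v(X)\|_{L^2(B_d)}$ in $L^3(\Lambda)$, where $B_d$ is a small disc of radius $d$ about a given point of $D'$.

Let $v^h=(S-1)H$ and $m(X)=\sup_{B_d}|v^h(X)|$. By \eqref{lam}, we need only bound $\|m\|_3$, and this norm is finite for each $j,t$. The function $v^h$ is holomorphic and bounded on $D'$. For small $d$, the three-circles theorem gives $\sup_{B_{5d}}|v^h|\le Cm^{5/6}$. By \eqref{N95} and \eqref{lam},
\begin{equation}\label{qN}
\big\|\,\|q+N\|_{L^1(B_{5d})}\big\|_2\le C\big(1+\|m\|_3^{3/2}\big).
\end{equation}

Cauchy's formula gives smooth kernels $\beta_1,\beta_2$ such that
\[
v^h(\zeta_*)=\int\beta_i(\zeta_*,\zeta)v^h(\zeta)\,dA,\qquad \zeta_*\in B_{3d/2}.
\]
We take them supported in $\zeta\in B_{3d}\setminus B_{2d}$ and $\zeta\in B_{5d}\setminus B_{4d}$, respectively. Let $\Pi_2$ be a Fourier multiplier on $\Lambda$ with symbol in $C_c^\infty(k(B_{4d}))$, equal to $1$ near $k(\overline{B_{3d}})$. Put $\Pi_1=1-\Pi_2$. Then
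\[
v^h(\zeta_*)=\sum_{i=1}^2\Pi_i\int\beta_i\,(v-r/2)\,dA+\sum_{i=1}^2\Pi_i\int\beta_i\,\big(r/2-(S-1)\lambda\big)dA .
\]
The second sum is bounded in $L^3(\Lambda)$ by \eqref{lam}. By \eqref{ellG}, the Fourier transform of the first is
\[
\sum_{i=1}^2\int\beta_i(\zeta_*,\zeta)\,\Pi_i(k)\frac{e^{i\eta}-1}{P_\zeta(k)}\,(\hat q+\hat N)(k;\zeta)\,dA .
\]
The factor $e^{i\eta}-1$ cancels $\sin\theta'$ in \eqref{symbol}, and the supports keep $k$ away from $k(\zeta)$. So the coefficient of $\hat q+\hat N$ is bounded in $H^2$ as a function of $\zeta$, uniformly in $k$. Since $L^1\subset H^{-2}$, Plancherel's theorem with values in $H^{-2}$ bounds the first sum in $L^2(\Lambda)$ by the right-hand side of \eqref{qN}.

Averaging over $\zeta_*\in B_{3d/2}$, we obtain $m\le m_1+m_2$ with
\[
\|m_1\|_2\le C\big(1+\|m\|_3^{3/2}\big),\qquad\|m_2\|_3\le C .
\]
The function $m$ is bounded. By Proposition \ref{decay}, $m\le\epsilon$ outside a ball depending only on $\epsilon$. Hence
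\[
\|m\|_3\le C_\epsilon+\|\min\{m_1,\epsilon\}\|_3\le C_\epsilon+\epsilon^{1/3}\|m_1\|_2^{2/3}\le C_\epsilon'+C\epsilon^{1/3}\|m\|_3 .
\]
Choosing $\epsilon$ small completes the proof.
\end{proof}

\subsection{The phase correction}
For regular data, $\Theta(\infty)$ is defined by \eqref{Theta} with no upper limit. Put
\begin{equation}\label{fdelta}
f_j=s_je^{i\Theta_j(\infty)},\qquad\delta(X)=\Im H(X)+\tfrac12\big(\Theta(\infty)-\Theta(t)\big).
\end{equation}

\begin{lemma}\label{phase}
The set $\{f_j\}$ is precompact in $\cH$. If $|t_j|\to\infty$ and $M\ge1$, then at $t=t_j$,
\[
t^{-2}\int_{|X|<M|t|}\|\delta(X)\|_{C^2(D')}\,dX\to0 .
\]
\end{lemma}
\begin{proof}
Let $\kappa=\one_{|X|>1}/Z$, $q_*=u_t+r\cosh\zeta$, and
\[
\mathcal A(X,t)=\frac1{4\pi}\Re(\kappa*q_*)(X,t).
\]
This function is harmonic in $\zeta$, and $\mathcal A(0,0)=-\Theta(\infty)/2$.

Test the imaginary part of \eqref{ellG} against a real $\beta\in C_c^\infty(D)$, and use \eqref{Gtail}. The oscillating part of $\Gamma q$ gains a factor $|X|^{-1}$ in its kernel after an integration by parts in $\zeta$. We get
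\[
\Big|\int\beta\,(\Im\ell-\mathcal A)\,dA\Big|\le C\|\beta\|_{C^1}\Big(\langle X\rangle^{-2}*(|u_t|+|r|)+\langle X\rangle^{-1}*\|N\|_{L^1(D)}\Big).
\]
By Lemma \ref{Nbound} and the Young and weak Young inequalities, the last bracket is bounded in $L^{10}\cap L^\infty(\Lambda)$. Using \eqref{lam} and the mean value property, we conclude that
\begin{equation}\label{HA}
\|\Im H(X)-\mathcal A(X)\|_{C^2(D')}\ \text{ is bounded in }L^{10}\cap L^\infty(\Lambda).
\end{equation}
In particular, $2\Im\ell(0)+\Theta(\infty)$ is bounded in $H^1_\loc$. Since $f_j=\tilde s_je^{2i\Im\ell_j(0)+i\Theta_j(\infty)}$, Proposition \ref{compact} gives the first assertion.

By \eqref{HA} and harmonicity, it remains to show that the supremum over $\zeta\in D$ of
\[
\Big|(\kappa*q_*)(X,t)-\int_{|X'|>|t|}\frac{q_*(X',0)}{Z(-X')}\,dX'\Big|
\]
has mean $o(1)$ over $|X|<M|t|$. Use a smooth radial partition to write $\kappa=\kappa_1+\kappa_2+\kappa_3$, with supports in
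\[
|X|\le2\epsilon|t|,\qquad \epsilon|t|\le|X|\le2|t|/\epsilon,\qquad |X|\ge|t|/\epsilon .
\]
Since $\|\sup_\zeta|\kappa_1|\|_1\le C\epsilon|t|$, the first part contributes $O(\epsilon)$ to the mean.

For the second part, Duhamel's formula and $\|e^r-1-r\|_1\le E$ give
\[
|\hat U(k,t)-e^{-i\omega t}\hat U(k,0)|\le E\omega|t|.
\]
So the $L^2$ norm of $\hat U(t)$ on $\{\omega<R/|t|\}$ tends to zero for every $R$. As $\|\kappa_2\|_2+|t|\,\|\omega(D)\kappa_2\|_2\le C_\epsilon$, it follows that $\kappa_2*q_*(t)\to0$ uniformly.

For the third part, $\|\omega(D)\kappa_3\|_2\le C\epsilon/|t|$ and
\[
\partial_tq_*=\partial_xu_x+(1-S^{-1})(e^r-1)+\cosh\zeta\,(S-1)u_t .
\]
Thus the derivatives of $\kappa_3*q_*$ in $x$ and in time, and its differences in $n$, are $O(\epsilon/|t|)$ at all times. Hence $(\kappa_3*q_*)(X,t)=(\kappa_3*q_*)(0,0)+O(\epsilon M)$. Finally, $(\kappa_3*q_*)(0,0)$ differs from the required integral by at most $C_\epsilon\|q_*(\cdot,0)\|_{L^2(|X|>|t|)}$, which tends to zero. Let $\epsilon\to0$.
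\end{proof}

\subsection{The asymptotic profile}

\begin{proposition}\label{weak}
If $f_j\to f$ in $\cH$ and $|t_j|\to\infty$, then
\[
e^{i\omega t_j+i\Theta_j(t_j)}\cF U_j(t_j)\rightharpoonup f\quad\text{weakly in }\cH .
\]
\end{proposition}
\begin{proof}
Write $t=t_j$ and $\Theta=\Theta_j(t_j)$, and fix $D'\Subset D$. Consider concentric discs with $B_{6d}\subset D'$, and let $\beta\in C_c^\infty(B_d)$. We shall prove that
\begin{equation}\label{goal}
\limsup_{j\to\infty}\Big|\int\big(e^{i\omega t+i\Theta}\cF U-f_j\big)\bar\beta\,dA\Big|\le Cd\,\|\beta\|_{L^\infty}\|f\|^2_{L^2(B_{6d})},
\end{equation}
with $C$ independent of $\beta$ and of the discs. This suffices. Indeed, split any function in $C_c^\infty(D')$ by a partition of unity at scale $d$ with bounded overlap, sum \eqref{goal}, and let $d\to0$.

{\it Step 1: a wave packet.} Define $\cW$ by $\hat\cW(k(\zeta))=\beta e^{-i\omega t-i\Theta}$, that is,
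\[
\cW(X)=\frac1{2\pi^2}\int\omega\beta\,e^{-2i\Phi-i\Theta}dA .
\]
The critical points of $\Phi$ solve $Z+t\cosh\zeta=0$, or $(t+x)z^2+2nz+t-x=0$. There is at most one in $\Sigma$, and it is nondegenerate. The equation can also be written $X=t\mathcal V(\zeta)$, with $\mathcal V$ smooth. The derivatives of $\Theta$ are $O(\sqrt{\log|t|})$. By stationary phase, for large $j$ there is a ball $\cO\subset\Lambda$, contained in $|X|<C|t|$, such that
\begin{equation}\label{packet}
|\cO|\le Cd^2t^2,\qquad|\cW|\le C\|\beta\|_{L^\infty}|t|^{-1},\qquad |\cW|\le C_\beta(|t|+|X|)^{-10}\ \text{ off }\cO .
\end{equation}
Let $\chi_d\in C_c^\infty(B_{3d})$ equal $1$ on $B_{2d}$, with $0\le\chi_d\le1$. We compute in two ways the pairing $\langle\mathcal T,\cW\rangle$ in $L^2(\Lambda)$ of the bounded function
\[
\mathcal T(X)=\int\chi_d\,g(X)\,dA=-\int\dbar\chi_d\;\Gamma(q+N)(X)\,dA ,
\]
where the second expression comes from \eqref{ellG}.

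{\it Step 2: the second expression.} For $\zeta$ in the support of $\dbar\chi_d$, the function with Fourier transform $\hat\cW/\bar P_\zeta$ is again a wave packet of the type \eqref{packet}. Its supremum over these $\zeta$ has $L^{5/2}$ norm $O(|t|^{-1/5})$. By Lemma \ref{Nbound}, the contribution of $N$ tends to zero.

The function $\hat q(k(\zeta');\zeta)$ is holomorphic in $\zeta$. At $\zeta=\zeta'$ it equals $\hat u_t-i\omega\hat u=-i\hat U$. For $\zeta'\in B_d$, \eqref{symbol} and Cauchy's formula give
\[
-\int\dbar\chi_d\,\frac{\hat q(k(\zeta');\zeta)}{P_\zeta(k(\zeta'))}\,dA=-\frac{\pi\hat U(k(\zeta'))}{2\omega(\zeta')} .
\]
Since $dk=2\omega\,dA$, Plancherel's theorem yields
\begin{equation}\label{way1}
\langle\mathcal T,\cW\rangle=\int e^{i\omega t+i\Theta}\,\cF U\,\bar\beta\,dA+o(1).
\end{equation}

{\it Step 3: the first expression.} Write $\lambda=\lambda_1+\lambda_2$ with $\lambda_1=\cC(\chi_{2d}g)$. The function $\lambda_2$ is holomorphic on $B_{4d}$. By Proposition \ref{decay}, it tends to zero in $C^2$ on compact subsets of $B_{4d}$, uniformly in $X$. By \eqref{fdelta}, $\mathcal T=\mathcal T_0+\mathcal T_1+\mathcal T_2$, where
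\begin{gather*}
\mathcal T_0=\int\chi_df_je^{-2i\Phi-i\Theta}dA,\qquad
\mathcal T_1=\int(\chi_ds)_X\big(e^{-2i\Im\lambda_2}-e^{2i\delta}\big)dA,\\
\mathcal T_2=\int\chi_d\,g\,\big(1-e^{2i\Im\lambda_1}\big)dA .
\end{gather*}
By Plancherel's theorem, $\mathcal T_0$ is bounded in $L^2(\Lambda)$, and $\langle\mathcal T_0,\cW\rangle=\int f_j\bar\beta\,dA$.

By \eqref{H2}, $\mathcal T_0+\mathcal T_1$ is bounded in $L^2(\Lambda)$, and hence so is $\mathcal T_1$. On the set where $\|\delta(X)\|_{C^2(D')}\le\epsilon$, the $L^2$ norm of $\mathcal T_1$ is at most $C_d\epsilon+o(1)$, again by \eqref{H2}. By Lemma \ref{phase}, the rest of $\cO$ has measure $o(t^2)$, so the $L^2$ norm of $\cW$ on it tends to zero. Hence $\langle\mathcal T_1,\cW\rangle\to0$.

Composition with a Lipschitz function vanishing at zero is bounded on $H^{1/2}(D)$. With constants independent of $d$, we thus have
\[
|\mathcal T_2|\le C\|\chi_dg\|_{H^{-1/2}}\|\lambda_1\|_{H^{1/2}(D)}\le C\|\chi_dg\|_{H^{-1/2}}\|\chi_{2d}g\|_{H^{-1/2}} .
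\]
Now \eqref{Hs} with $\sigma=1/2$, \eqref{packet} and $|s|=|f_j|$ give
\[
|\langle\mathcal T_2,\cW\rangle|\le Cd\,\|\beta\|_{L^\infty}\|f_j\|^2_{L^2(B_{6d})}+o(1).
\]
Comparison with \eqref{way1} proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{asy} and Corollary \ref{cor}}\label{proofasy}
Approximate $(u^0,u^1)$ in $\cE$ by $C_c^\infty$ data. By Lemma \ref{phase}, we may pass to a subsequence with $f_j\to f$. Then $\|f\|^2_\cH=E$ by \eqref{Planch}.

For fixed $t$, we have $U_j(t)\to U(t)$ in $L^2$, $r_j(t)\to r(t)$ uniformly, and $\Theta_j(t)\to\Theta(t)$ locally uniformly. Proposition \ref{decay} therefore gives $\|r(t)\|_\infty\to0$. Given $|t_i|\to\infty$, choose $j_i\uparrow\infty$ so fast that the errors in $U$ and $\Theta$ at time $t_i$ tend to zero. Proposition \ref{weak}, applied to $(u_{(j_i)},t_i)$, shows that
\[
e^{i\omega t+i\Theta(t)}\cF U(t)\rightharpoonup f,\qquad t\to\pm\infty .
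\]
Since $\|r(t)\|_2$ is bounded and $\|r(t)\|_\infty\to0$,
\[
\|\cF U(t)\|_\cH^2=E-\int_\Lambda\Big(e^r-1-r-\frac{r^2}2\Big)dX\to E=\|f\|_\cH^2 .
\]
So the convergence is strong, which is \eqref{mainasy}.

Uniqueness of $f$ is clear. Taking a constant sequence shows that the profile of $u_{(j)}$ is $f_j$. By uniqueness and precompactness, $f_j\to f$ along every approximating sequence. Continuity on $\cE$ follows by a diagonal argument. This proves Theorem \ref{asy}.

Under the hypothesis of Corollary \ref{cor} (1), $\Theta(t)$ converges locally uniformly. Hence $e^{i\omega t}\cF U(t)\to e^{-i\Theta(\infty)}f$ as $t\to\pm\infty$. The weighted condition implies this hypothesis by the Cauchy--Schwarz inequality.

For (2), take any $C_c^\infty$ data and add to $u^1$ the $L^2$ function
\[
\frac{\epsilon\,n}{|X|^2\log|X|}\one_{|X|>2},\qquad\epsilon\ne0.
\]
Such data are dense. Replacing the sum over $n$ in \eqref{Theta} by an integral changes the contribution of this function by a convergent quantity. For $\Im c>0$,
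\[
\frac1{2\pi}\int_0^{2\pi}\frac{\cos\alpha\,d\alpha}{\cos\alpha+c\sin\alpha}=\frac1{1-ic}.
\]
Therefore
\[
\Theta(t,\zeta)=\epsilon\log\log|t|\;\Re\frac1{1-i\sinh\zeta}+\Theta_0(\zeta)+o(1).
\]
The coefficient of $\log\log|t|$ is a nonconstant harmonic function. By nonstationary phase, $e^{-i\Theta(t)}f\rightharpoonup0$, while its norm equals $\sqrt E>0$. \qed

\appendix
\section{\bf Positivity and convexity of the determinant}\label{app}

The function $G$ is, up to normalization, an extended discrete sine kernel of the kind that describes nonintersecting paths \cite{BS}, and $F$ plays the role of a free energy. We prove Lemma \ref{convex} by a Jost--Pais reduction \cite{GM} on a finite ring, followed by the log-convexity argument of Kingman \cite{Kingman}.

Fix $\zeta\in\Sigma$ and a large odd integer $\mathsf N$. Restrict $p,r$ to $|n|<\mathsf N/2$ and regard them as independent functions on $(\Z/\mathsf N\Z)\times[-L,L]$. After conjugation by $e^{n\rho}$, the relevant matrices are
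\[
J=\tfrac12(e^\rho S+e^{-\rho}S^{-1}),\qquad V_{\mathsf N}=p+e^{-\rho}S^{-1}(e^r-1).
\]
Let $\Pi$ be the orthogonal projection onto the span of the vectors $(e^{i\tau n})_n$ with $\tau\in2\pi\Z/\mathsf N$ and $|\tau|<\theta$. It commutes with $J$, and its rank $m$ is odd. Put
\[
G_{\mathsf N}(x)=\tfrac12e^{xJ}(\one_{x>0}-\Pi).
\]
The entries of $G_{\mathsf N}$ are uniformly bounded for $|x|\le2L$ and are Riemann sums for those of $e^{-n\rho}G$. With the weight $\langle n\rangle^{-2}$, the operators $G_{\mathsf N}V_{\mathsf N}$ thus converge in Hilbert--Schmidt norm, and $\dett(1-G_{\mathsf N}V_{\mathsf N})\to\dett(1-GV)$.

We have $G_{\mathsf N}V_{\mathsf N}=Q-R$, where $Q$ is a Volterra operator and $R$ has the finite-rank kernel $\frac12e^{xJ}\Pi e^{-yJ}V_{\mathsf N}(y)$. Let $M$ be the propagator of $\phi'=(J+V_{\mathsf N}/2)\phi$ from $-L$ to $L$. The product rule and Duhamel's formula give
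\begin{align*}
\dett(1-Q+R)&=e^{-\tr R}\det\big(1+(1-Q)^{-1}R\big)\\
&=e^{-\tr R}\det\nolimits_{\operatorname{ran}\Pi}\big(\Pi e^{-LJ}Me^{-LJ}\Pi\big).
\end{align*}
Here
\[
\tr R=\frac m{2\mathsf N}\int p+c_{\mathsf N}\int(e^r-1),\qquad c_{\mathsf N}=\frac{e^{-\rho}}{2\mathsf N}\sum_{|\tau|<\theta}\cos\tau\to\frac{e^{-\rho}\sin\theta}{2\pi}.
\]

Up to a positive factor independent of $(p,r)$, the last determinant is $\langle(\wedge^mM)\Omega,\Omega\rangle$, where $\Omega$ spans $\wedge^m\operatorname{ran}\Pi$. By Vandermonde's formula, we may take the coordinates of $\Omega$ to be
\[
\prod_{i<i'}\sin\frac{\pi(n_{i'}-n_i)}{\mathsf N}>0,\qquad 0\le n_1<\dots<n_m<\mathsf N .
\]
The generator of $\wedge^mM$ has diagonal entries that are linear in $p$. Its nonzero off-diagonal entries are $e^\rho/2$ or $e^{r_n-\rho}/2$; the sign arising from a jump around the ring is $(-1)^{m-1}=1$. The Dyson expansion in the off-diagonal part therefore expresses $\langle(\wedge^mM)\Omega,\Omega\rangle$ as a positive superposition of exponentials of real linear functionals of $(p,r)$. This quantity is positive, and its logarithm is convex by H\"older's inequality. Consequently,
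\[
F_{\mathsf N}=\log\dett(1-G_{\mathsf N}V_{\mathsf N})+c_{\mathsf N}\int(e^r-1-r)
\]
is well defined and convex in $(p,r)$. It vanishes to second order at $(0,0)$, so $F_{\mathsf N}\ge0$. This bounds the determinants from below uniformly in $\mathsf N$. Letting $\mathsf N\to\infty$ and using $\int_\Lambda r=0$ proves Lemma \ref{convex}. \qed

\begin{thebibliography}{99}

\bibitem{BS} A. Borodin and S. Shlosman, \emph{Gibbs ensembles of nonintersecting paths}, Comm. Math. Phys. \textbf{293} (2010), 145--170.

\bibitem{CBCK} M. Calabrese, G. Biondini, C. Chong and P. Kevrekidis, \emph{Wedge problems and dispersive shock waves in the two-dimensional Toda lattice}, arXiv:2608.27415.

\bibitem{Chen} X. Chen, \emph{Scattering for the KP-II equation}, arXiv:2610.13753.

\bibitem{Darboux} G. Darboux, \emph{Le\c{c}ons sur la th\'eorie g\'en\'erale des surfaces}, vol. II, Gauthier-Villars, Paris, 1889.

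\bibitem{DZ} P. Deift and X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. \textbf{137} (1993), 295--368.

\bibitem{GM} F. Gesztesy and K. A. Makarov, \emph{(Modified) Fredholm determinants for operators with matrix-valued semi-separable integral kernels revisited}, Integral Equations Operator Theory \textbf{47} (2003), 457--497.

\bibitem{Gr} P. G. Grinevich, \emph{Nonsingularity of the direct scattering transform for the KP II equation with a real exponentially decaying-at-infinity potential}, Lett. Math. Phys. \textbf{40} (1997), 59--73.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941.

\bibitem{HWZ} L. Huang, D.-S. Wang and X. Zhu, \emph{Long-time asymptotics of the Tzitz\'eica equation on the line}, arXiv:2404.04999.

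\bibitem{Kingman} J. F. C. Kingman, \emph{A convexity property of positive matrices}, Quart. J. Math. Oxford \textbf{12} (1961), 283--284.

\bibitem{KT} H. Kr\"uger and G. Teschl, \emph{Long-time asymptotics of the Toda lattice for decaying initial data revisited}, Rev. Math. Phys. \textbf{21} (2009), 61--109.

\bibitem{LS1} V. D. Lipovskii and A. V. Shirokov, \emph{$2+1$ Toda chain. I. Inverse scattering method}, Theoret. and Math. Phys. \textbf{75} (1988), 555--566.

\bibitem{LS2} V. D. Lipovskii and A. V. Shirokov, \emph{$2+1$ Toda chain. II. Hamiltonian formalism}, Theoret. and Math. Phys. \textbf{84} (1990), 718--728.

\bibitem{LW} Y. Liu and J. Wei, \emph{Nondegeneracy of the traveling lump solution to the $2+1$ Toda lattice}, arXiv:1704.04245.

\bibitem{Mik} A. V. Mikhailov, \emph{Integrability of a two-dimensional generalization of the Toda chain}, JETP Lett. \textbf{30} (1979), 414--418.

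\bibitem{Miz} T. Mizumachi, \emph{Transverse linear stability of line solitons for 2D Toda}, Partial Differ. Equ. Appl. \textbf{6} (2025), Paper No. 46.

\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. \textbf{220} (2020), 395--451.

\bibitem{Perry} P. A. Perry, \emph{Global well-posedness and long-time asymptotics for the defocussing Davey--Stewartson II equation in $H^{1,1}(\CC)$}, J. Spectr. Theory \textbf{6} (2016), 429--481.

\bibitem{Simon} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., Providence, 2005.

\bibitem{Vekua} I. N. Vekua, \emph{Generalized Analytic Functions}, Pergamon Press, Oxford, 1962.

\bibitem{VA} J. Villarroel and M. J. Ablowitz, \emph{On the inverse scattering transform of the $2+1$ Toda equation}, Phys. D \textbf{65} (1993), 48--70.

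\end{thebibliography}
\end{document}
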